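\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Kos}{\mathrm{Kos}}
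\newcommand{\sm}{\smallsetminus}
\newcommand{\Zz}{Z_{\rm zero}}
\newcommand{\Zt}{Z_{\rm top}}

\title[The integral cohomology of $\cM_3\sm\cH_3$ and $\cM_3$]{The integral cohomology of the stacks of plane quartics and of smooth curves of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give generators and relations for the integral cohomology of the stack of smooth non-hyperelliptic complex curves of genus $3$, as a module over its Chow ring. The Chow ring is a direct summand. We then determine every integral cohomology group of $\cM_3$.
\end{abstract}

\maketitle

\section*{Introduction}

With rational coefficients, the stack $\cQ:=\cM_3\sm\cH_3$ of smooth non-hyperelliptic curves of genus $3$ is very simple: its Chow ring is $\mathbb Q$, and its cohomology has just one more class, in degree $6$ \cite{Loo}. The integral theory is much richer. Di Lorenzo, Fulghesu and Vistoli \cite{DLFV} proved that in characteristic $\neq2,3$ the Chow ring of $\cQ$ is
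\begin{equation}\label{eq:A}
A:=\Z[\lambda_1,\lambda_2,\lambda_3]/(9\lambda_1,\ 6(\lambda_1^2+4\lambda_2),\ \lambda_1\lambda_2-28\lambda_3,\ \lambda_1^3+28\lambda_3),
\end{equation}
where the $\lambda_i$ are the Chern classes of the Hodge bundle. Later Pernice \cite{Per} computed the Chow ring of $\overline{\cM}_3$ over $\Z[1/6]$, and Bishop \cite{Bis} the integral Chow rings of $\cM_3$ and $\mathcal A_3$ over $\C$.

The literature on integral cohomology is smaller. Genus $2$ is treated in \cite{BC}. In genus $3$, the torsion in degree $3$ is the Brauer group, computed in \cite{DLP}, and the odd torsion of $H^n(\cM_3;\Z)$ for $n>7$ is given by Xia's computations of Farrell cohomology \cite{Xia1,Xia2}.

We work over $\C$ and extend \eqref{eq:A} from algebraic classes to all classes. Give $\lambda_i$ degree $2i$, and set
\[ g(t):=t^3+t^4+2t^5+2t^6+4t^7+4t^8+4t^9+4t^{10}+2t^{11}+3t^{12}+t^{13}+t^{15}. \]

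\begin{maintheorem}\label{mt1}
The cycle map $A\to H^*(\cQ;\Z)$ is injective, and as a graded $A$-module
\[ H^*(\cQ;\Z)=A\oplus\frac{A}{(\lambda_1,12\lambda_2,2\lambda_3)}\,\omega\oplus\frac{A}{(4)}\,\theta\oplus\frac{A}{(3,\lambda_1)}\{\xi_1,\xi_2,\zeta\}\oplus\bigoplus_{i=1}^{29}\frac{A}{(2)}\,\eta_i. \]
Here $\deg\xi_i=5$, $\deg\omega=\deg\zeta=6$, $\deg\theta=9$ and $\sum t^{\deg\eta_i}=g(t)$. After inverting $2$ we have $\xi_1\xi_2=-\xi_2\xi_1=\lambda_2\zeta$, and all other products of two of $\omega,\xi_1,\xi_2,\zeta$ vanish.
\end{maintheorem}

This is a presentation of the cohomology ring over $\Z[1/2]$. At the prime $2$ we describe the mod $2$ cohomology ring by explicit congruences (Theorem \ref{thm:ring}), but we do not list the products of the integral generators.

We can also put the hyperelliptic curves back. This gives the integral cohomology of the mapping class group of genus $3$.

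\begin{maintheorem}\label{mt2}
The group $H^n(\cM_3;\Z)$ is a direct sum of copies of the cyclic groups below. The multiplicity of each is the coefficient of $t^n$ in the corresponding series.
\begin{align*}
\Z&:\ 1+t^2+t^6,\\
\Z/2&:\ \frac{g(t)+t^{12}}{(1-t^4)(1-t^6)}+\frac{2t^5+t^6+3t^7+2t^8+3t^9+t^{10}+t^{11}+t^{12}}{(1-t^2)(1-t^3)(1-t^4)},\\
\Z/4&:\ \frac{t^6+t^9}{(1-t^4)(1-t^6)}+\frac{t^{10}}{1-t^4}+\frac{t^4}{(1-t^2)(1-t^4)},\qquad \Z/8:\ \frac{t^4}{1-t^2},\\
\Z/3&:\ \frac{t^4+t^5+t^{10}}{1-t^4},\qquad \Z/9:\ \frac{t^4}{1-t^2},\qquad \Z/7:\ \frac{t^4}{1-t^2}+\frac{t^6}{1-t^6}.
\end{align*}
\end{maintheorem}

For instance $H^4(\cM_3;\Z)=\Z/2\oplus\Z/12\oplus\Z/504$ and $H^5(\cM_3;\Z)=(\Z/2)^3\oplus\Z/6$.

We use \eqref{eq:A}, and the resolution of the discriminant by which Vassiliev \cite{Vas} computed the real cohomology of the space of smooth quartics. Most of its strata are rationally acyclic, but almost none is integrally acyclic. The main difficulty is the prime $2$. We regroup the strata until their total rank equals the lower bound given by the quartics with a Klein four-group of symmetries. All remaining differentials are then divisible by $2$, and dividing them by $2$ leaves little more than a Koszul complex.

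\subsection*{Description of contents}
Section \ref{s1} introduces the resolution and its strata, and Section \ref{s2} collects the topological tools. Sections \ref{s3} and \ref{s4} study the strata related to lines and to conics. We compute the cohomology of $\cQ$ at the prime $2$ in Section \ref{s5}, and at odd primes in Section \ref{s6}. Section \ref{s7} supplies what we need on $\cH_3$. The Main Theorems are deduced in Section \ref{s8}.

\section{The stack of smooth plane quartics}\label{s1}

\subsection{The stack $\cQ$}
Let $E$ be the standard representation of $\GL_3$, let $W:=\Sym^4E^\vee\otimes\det E$, and let $U\subset W$ be the set of smooth quartics. Then $\cQ=[U/\GL_3]$ \cite[Section 7]{DLFV}. The Chern classes $c_i$ of $E$ agree with the $\lambda_i$ up to the sign $(-1)^i$, which does not affect \eqref{eq:A}.

We write $T\subset\GL_3$ for the diagonal torus and $\ell_1,\ell_2,\ell_3$ for the Chern roots. Let $V\subset\mu_4^2$ be the $2$-torsion and the $4$-torsion of $T\cap\SL_3$.

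\subsection{A resolution of the discriminant}
Let $\cC$ be the convex cone generated by the tensors $v^{12}\otimes\bar v^{12}$, $v\in E$. It is closed and $\GL_3$-invariant. Using unit vectors, we write its elements as measures $\mu=\sum a_i\delta_{x_i}$ on $\PP^2$, with $a_i>0$.

This expression need not be unique, but $\int|\phi|^2d\mu$ is well defined for every form $\phi$ of degree $\le12$. Hence the conics containing the support depend only on $\mu$, and so does
\[ L_\mu:=\{f\in W:\ f\text{ is singular at every }x_i\}. \]
For the same reason, an expression with at most six points is the only expression of its measure. We define the closed subset
\[ \cZ:=\{(f,\mu):f\in L_\mu\}\subset W\times\cC. \]

\subsection{Stratification of $\cZ$}
A \emph{quadrangle} is a set of four points, no three collinear. Its \emph{diagonal points} are the nodes of the three singular conics containing it. The following list is essentially that of \cite{Vas}. Its last column is explained in Section \ref{s2}.

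\begin{lemma}
The cone $\cC$ is the disjoint union of the following sets $\Lambda_i$, and each $\Lambda_{\le i}$ is closed.
\[\begin{array}{r|l|c|c}
i&\text{support of }\mu&\dim L_\mu&\text{shift}\\ \hline
0&\text{empty}&15&0\\
1&\text{one point}&12&1\\
2&\text{two points}&9&2\\
3&\text{three collinear points}&7&3\\
4&\text{at least four collinear points}&6&4\\
5&\text{a triangle}&6&3\\
6&\text{three points on a line and one off it}&4&4\\
7&\text{at least four points on a line and one off it}&3&5\\
8&\text{a quadrangle}&3&4\\
9&\text{a quadrangle and one diagonal point}&2&5\\
10&\text{any other subset of a singular conic}&1&\\
11&\text{at least five points on a smooth conic}&1&5\\
12&\text{a quadrangle and two diagonal points}&1&6\\
13&\text{anything else}&0&
\end{array}\]
\end{lemma}

\begin{proof}
A quartic singular at three points of a line contains the line. If it is singular at four, it contains the line twice. This gives the rows $i\le7$, where the support lies in the union of a line and a point.

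Any other support contains a quadrangle. By B\'ezout's theorem, the quartics singular there are the products of two conics of its pencil. Such a product is singular at a further point $x$ exactly when it is the square of the conic through $x$, or one of its factors is singular at $x$. This gives the other rows.

The set $\Lambda_{\le9}$ is defined by $\dim L_\mu\ge2$, and $\Lambda_{\le12}$ by $L_\mu\ne0$. The other unions are defined by closed conditions on the support.
\end{proof}

Let $\cK:=\Lambda_{\le11}$ be the set of measures supported on a conic. For $i\le11$ let $Z_i\subset\cZ$ be the vector bundle over $\Lambda_i$ with fibre $L_\mu$. We divide the rest of $\cZ$ into
\[ \Zz:=\{0\}\times(\cC\sm\cK),\qquad \Zt:=\{(f,\mu)\in\cZ:f\ne0,\ \mu\in\Lambda_{12}\}. \]
The set $\Zt$ is open, and its quartics are the unions of four general lines. We also set
\[ F_0:=Z_0,\quad F_1:=Z_{\le1},\quad F_2:=Z_{\le2},\quad F_3:=Z_{\le5},\quad F_4:=Z_{\le7}. \]

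The supports in rows $8,9,12$ form single $\PGL_3$-orbits, with stabilizers $S_4,D_8,S_4\subset\SO_3$. The sign of the permutation action on the support is nontrivial in rows $8$ and $9$, and its kernel in $D_8$ is a Klein group. In row $12$ the sign is trivial, and $S_4$ acts trivially on $L_\mu$.

\section{Equivariant homology}\label{s2}

Let $G$ be a subgroup of $\GL_3$ and $Y\subset\cZ$ a locally closed invariant subset. We regard $\cC$ as $\{0\}\times\cC$. Set
\[ h^n(Y):=H^{BM,G}_{30-n}(Y), \]
the equivariant Borel--Moore homology. We may always replace $G$ by a maximal compact subgroup. For $Y'\subset Y$ closed there is an exact sequence of $H^*(BG)$-modules
\begin{equation}\label{eq:les}
\cdots\to h^n(Y')\to h^n(Y)\to h^n(Y\sm Y')\xrightarrow{\partial}h^{n+1}(Y')\to\cdots.
\end{equation}
We call $Y$ \emph{acyclic} if its ordinary Borel--Moore homology vanishes; then $h(Y)=0$. We write $b(Y)$ for the total dimension of this homology over $\F_2$.

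Let $B_n(X)$ be the space of $n$-element subsets of $X$, and $\sgn$ its sign local system. For $i=0,1,2,3,5,6,8,9$, Poincar\'e duality identifies $h(Z_i)$ with the equivariant cohomology of the space of supports with coefficients in $\sgn$. Degrees are raised by the shift in the table.

\subsection{Cones and configurations}
For a line or smooth conic $\PP^1$ and $n\le4$, let $\Phi_n$ be the set of measures on $\PP^1$ that are not supported on $\le n$ points.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item A closed cone in $\cC$ that is stable under adding some $\delta_x$ is acyclic.
\item The boundary map followed by restriction,
\[ H^{BM}_{3n+1-j}(\Phi_n)\to H^j(B_n(\PP^1);\sgn)\to H^j(B_n(\C);\sgn), \]
is an isomorphism. In particular
\[ H^j(B_n(\PP^1);\sgn)\simeq H^j(B_n(\C);\sgn)\oplus H^{j-2}(B_{n-1}(\C);\sgn).\]
\item We have $h(\cZ)\simeq H^*_G(U)$. The fibre of $\Lambda_{10}$ over each singular conic is acyclic.
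\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the link of the cone is star-shaped. For (2), apply (1) to all measures on $\PP^1$, and to those with at most $n-1$ points in $\C$.

By (1), the fibre of $\cZ\to W$ over a singular quartic is acyclic, while over $U$ the map is an isomorphism. Finally, on a pair of lines, the measures in $\Lambda_{\le9}$ and those in $\Lambda_{\le10}$ are both stable under adding the node.
\end{proof}

The shifts in rows $4,7,11$ refer to the degree $j$ in (2). We use two standard computations.

First, $H^*(B_n(\C);\sgn)$ is computed by the Fox--Neuwirth complex. Its basis is the set of compositions of $n$, and adjacent parts $a,b$ merge with coefficient $\pm\binom{a+b}{a}$. The groups $H^0,H^1,\dots$ are
\begin{equation}\label{eq:braid}
n=2:\ 0,\Z/2;\qquad n=3:\ 0,\Z/2,\Z/3;\qquad n=4:\ 0,\Z/2,\Z/3,\Z/2.
\end{equation}
Second, let $X$ be a connected surface with mod $2$ Betti numbers $b_1,b_2$. By \cite{BCT}, the mod $2$ Poincar\'e polynomial of $B_n(X)$ is the coefficient of $s^n$ in
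\begin{equation}\label{eq:BCT}
(1-st)^{-b_1}(1+st^2)^{b_2}\prod_{j\ge0}(1-s^{2^j}t^{2^j-1})^{-1}.
\end{equation}

\subsection{The prime two}
\begin{lemma}\label{lem:rank}
Let $G=\SL_3$ or $\SO_3$. The rank of $h(Y;\F_2)$ over $H^*(BG;\F_2)$ equals $b(Y^V)$, and it is at most $b(Y)$. If it equals $b(Y)$, then $h(Y;\F_2)$ is free on lifts of a basis of the ordinary homology. If in addition the ordinary $\Z_{(2)}$-homology is killed by $2$, then so is $h(Y;\Z_{(2)})$.
\end{lemma}

\begin{proof}
By Leray--Hirsch, passing from $G$ to $V$ is an extension of scalars. So the localization theorem \cite{Qui} gives the rank. It equals $b(Y)$ exactly when the spectral sequence over $BG$ degenerates. In that case the Bockstein acts on the associated graded module through the fibre. A finitely generated $\Z_{(2)}$-homology is killed by $2$ if and only if its Bockstein complex is exact, which gives the last claim.
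\end{proof}

The next lemma is an elementary case of the d\'ecalage of \cite[\S8]{BO}.

\begin{lemma}\label{lem:half}
Suppose that $\partial=0$ in \eqref{eq:les} with coefficients in $\F_2$. Then over $\Z_{(2)}$ the map $\partial$ kills the elements of order $2$, and there is an exact sequence
\[ \cdots\to2h^n(Y')\to2h^n(Y)\to2h^n(Y\sm Y')\xrightarrow{2\gamma\mapsto\partial\gamma}2h^{n+1}(Y')\to\cdots. \]
\end{lemma}

\begin{proof}
Each $\partial\gamma$ vanishes mod $2$, so it is divisible by $2$. An element of order $2$ in $h(Y\sm Y')$ is the Bockstein of a mod $2$ class, and that class lifts to $Y$. So the element lifts to one of order $2$. This shows that the last arrow is well defined, and gives exactness at $2h(Y)$. Exactness elsewhere follows from \eqref{eq:les}.
\end{proof}

\subsection{Odd primes}
The following is a form of Brown's theorem on groups of $p$-rank one \cite[Chapter X]{Bro}.

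\begin{lemma}\label{lem:brown}
Let $\mathcal N$ be $\cQ$ or $\cH_3$, and let $d$ be its dimension. Let $\mathcal N'$ be the stack of curves in $\mathcal N$ with a subgroup of automorphisms of order $3$. Then $H^n(\mathcal N;\Z_{(3)})\to H^n(\mathcal N';\Z_{(3)})$ is onto for $n=d$ and bijective for $n>d$.
\end{lemma}

\begin{proof}
By Riemann--Hurwitz, $(\Z/3)^2$ does not act faithfully in genus $3$. So the automorphism groups have cyclic Sylow $3$-subgroups. In such a group the subgroups of order $3$ are conjugate, and by Swan's theorem their normalizer has the same $3$-local cohomology as the group.

Push forward to the coarse space of $\mathcal N$. The relative cohomology of $\mathcal N'\to\mathcal N$ becomes that of $j_!\Z_{(3)}$, where $j$ is the inclusion of the complement of the image. The coarse space is affine, so Artin vanishing applies.
\end{proof}

\subsection{Residues at nodal quartics}
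Let $f$ have $k$ nodes and no other singularities. Near $f$ the discriminant has normal crossings. So $U$ contains a small torus $T_f\simeq(S^1)^k$, invariant under any given finite group fixing $f$.

Suppose that an elementary abelian $p$-group $\Gamma$ fixes $f$ and acts on $T_f$ by permuting the factors. Let $\eu_f$ be the Euler class of $\R^k/(\R^k)^\Gamma$. The localization formula reads
\begin{equation}\label{eq:loc}
\int_{T_f^\Gamma}\gamma=\pm\,\eu_f\int_{T_f}\gamma\qquad\text{in }H^*(B\Gamma;\F_p).
\end{equation}
Near $f$, the space $\cZ$ is a ball times $k$ copies of $\{(z,a)\in\C\times\R_{\ge0}:az=0\}$. Hence, if $k\le3$ and $\gamma$ comes from $h(F_k)$, then $\pm\int_{T_f}\gamma$ is the value at $f$ of its image in $h(F_k\sm F_{k-1})$.

\section{Points and lines}\label{s3}

In this section $G=\GL_3$ or $\SL_3$.

\subsection{The Koszul complex}
The bundle of first jets of quartics on $\PP^2$ is $J=E^\vee\otimes\det E\otimes\mathcal O(3)$. If $\sigma$ is the hyperplane class, then $c_3(J)=\alpha_1\sigma^2+\alpha_2\sigma+\alpha_3$, where
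\[ \alpha_1=-9c_1,\qquad\alpha_2=3c_1^2-24c_2,\qquad\alpha_3=c_1c_2-28c_3. \]
These are the classes $\alpha_i$ of \cite{DLFV} with $h_4=c_1$. Let $\Kos$ be their Koszul complex over $H^*(BG)$, with generators $e_i$ of degree $2i-1$ and $de_i=\alpha_i$.

\begin{propos}\label{prop:kos}
There are maps $\Kos_k\to h(F_k\sm F_{k-1})$, for $0\le k\le3$, which commute with the boundary maps and are isomorphisms modulo torsion. The torsion of $h(Z_0),h(Z_1),h(Z_2),h(Z_5)$ is killed by $1,1,2,6$ respectively.
\end{propos}

\begin{proof}
Let $\gamma_1=1,\gamma_2,\gamma_3$ be the basis of $H^*_G(\PP^2)$ dual to $\sigma^2,\sigma,1$. Let $\Omega_k\subset W\times(\PP^2)^k$ be the locus where the $k$ jets vanish, and $[\Omega_k]$ its localized Euler class. The map
\[ \Omega_k\times\R_{\ge0}^k\to F_k,\qquad(f,x_i,a_i)\mapsto\Big(f,\sum a_i\delta_{x_i}\Big) \]
is proper and takes the boundary of the orthant into $F_{k-1}$. For $i_1<\dots<i_k$, send $e_{i_1}\cdots e_{i_k}$ to the image of $((\gamma_{i_1}\times\dots\times\gamma_{i_k})\cap[\Omega_k])\times[\R^k_{>0}]$.

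On the $j$-th face the map factors through $\Omega_{k-1}$. Pushing forward replaces $\gamma_{i_j}$ by $\int\gamma_{i_j}c_3(J)=\alpha_{i_j}$. So we have a map of complexes.

The cases $k=0,1$ are clear. The strata $Z_3,Z_4$ are rationally acyclic by \eqref{eq:braid}. For $Z_2$ and $Z_5$, pull back to ordered configurations. This map has kernel killed by $k!$, and takes values in the $S_k$-anti-invariants of $\Z[\ell_1,\ell_2,\ell_3]$ (modulo $c_1$, for $\SL_3$). Our classes go to the determinants $\det(\gamma_{i_a}(-\ell_b))$, which form a basis of the anti-invariants.
\end{proof}

\subsection{Collinear points}
\begin{lemma}\label{lem:lines}
Let $(Y,s)$ be $(Z_3\cup Z_4,3)$ or $(Z_6\cup Z_7,4)$.
\begin{enumerate}
\item For the trivial group, $h(Y;\Z_{(2)})$ consists of one $\Z/2$ in each of the degrees $s+1,s+3,s+5$.
\item For $\GL_3$, we have $h(Y;\Z[1/2])\simeq\F_3[c_1,c_2]$. The generator has degree $s+2$, and comes from $H^2(S_3;\sgn)$ on the closed stratum.
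\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $Y$ fibres over a space homotopy equivalent to the dual plane. Its boundary map is that of Lemma \ref{lem:cone}(2) for $n=3$, multiplied by the Euler class of the quotient of the two bundles $L_\mu$. This quotient is spanned by the equation of the line times the binary cubic vanishing at the three points.

(1) Fix the line. The space $B_3(\PP^1)$ is the complement of an irreducible quartic surface in $\PP^3$, and is homotopy equivalent to the $3$-manifold $\SO(3)/S_3$. Its mod $2$ Betti numbers are $1,1,1,1$, and the Euler class generates $H^2(B_3(\PP^1);\Z)=\Z/4$. By Poincar\'e duality, the mod $2$ boundary map is injective with image $H^2\oplus H^3$. So only $H^1(B_3(\PP^1);\sgn)=\Z/2$ remains in the fibre.

(2) The cone $\Phi_2$ is $\Z[1/2]$-acyclic. Hence the boundary map between the two sets $\Lambda_i$ is an isomorphism. By \eqref{eq:braid}, both sides are shifts of $H^*(B(\GL_1\times\GL_2);\F_3)$.

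Let $l,m_1,m_2$ be the Chern roots of $E^\vee$, with $l$ corresponding to the line. The Euler class is $l+\frac32(m_1+m_2)-(l+m_1+m_2)=\frac12(m_1+m_2)$. Multiplication by it is injective, with cokernel $\F_3[l,m_1m_2]=\F_3[c_1,c_2]$.
\end{proof}

\section{Measures supported on a conic}\label{s4}

In this section $G=\SL_3$ and coefficients are in $\F_2$. The centre $\mu_3$ can therefore be ignored in stabilizers. Set
\[ [n]:=1+t+\dots+t^{n-1},\qquad P_1:=1+t^2+t^4,\qquad P_2:=(1+t^2)(1+t^3). \]
Write $H^*(BV)=\F_2[\chi_1,\chi_2,\chi_3]/(\sum\chi_i)$. Its $S_3$-invariants are $D:=\F_2[d_2,d_3]$, where the $d_i$ are the elementary symmetric functions.

We recall some facts from \cite{AM}. We have $H^*(B\SO_3)=\F_2[w_2,w_3]$, with $c_i=w_i^2$. We have $H^*(BD_8)=\F_2[a,b,w]/(ab)$, where $Sq^1w=(a+b)w$ and $a,b$ are the two characters with Klein kernel. The rings $H^*(BD_8)$ and $H^*(BS_4)$ are free over $\F_2[w_2,w_3]$, with generators counted by $[2][3]$ and $[4]$.

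A check on monomials shows that $Sq^1+a$ is exact. Hence
\begin{equation}\label{eq:D8}
2H^*(BD_8;\sgn\otimes\Z_{(2)})=0,\qquad 2H^*(BS_4;\sgn\otimes\Z_{(2)})=0.
\end{equation}

Let $\Fl$ be the flag manifold of $E$. Since $\Fl/S_2$ is an $\R\PP^2$-bundle over $\PP^2$, Leray--Hirsch gives it the Poincar\'e polynomial $[3]P_1$. The module $\F_2[S_3/S_2]$ is the sum of $\F_2$ and a projective simple module. The latter occurs in $H^*(\Fl)$ once in degree $2$ and once in degree $4$. So $\Fl/S_3$ has Poincar\'e polynomial $[3]P_1-t^2-t^4=[7]$.

\begin{lemma}\label{lem:lp}
The cone $\Lambda_{\le7}$ is $\F_2$-acyclic.
\end{lemma}

\begin{proof}
Send $\delta_x$ to the orthogonal projection onto $x$. This defines a proper map from $\Lambda_{\le7}$ to the acyclic cone of positive semidefinite Hermitian matrices. It suffices to show that each fibre has the cohomology of a point. Over a singular matrix the fibre is convex and nonempty.

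Let $M$ be positive definite, and let $\mu$ be a measure over $M$ supported on a line and a point $x$. The line must be $x^\perp$ for the inner product defined by $M^{-1}$. So the space of pairs $(x,\mu)$ maps onto $\PP^2$ with compact convex fibres. The point $x$ is determined by $\mu$ unless $\mu$ is a triangle, and the triangles over $M$ are the orthogonal frames. Thus the fibre has the cohomology of the homotopy pushout of
\[ \PP^2\leftarrow\Fl/S_2\to\Fl/S_3. \]
The classes $\sigma,\sigma^2$ are not $S_3$-invariant on $\Fl$. They therefore span a complement of $H^*(\Fl/S_3)$ in $H^*(\Fl/S_2)$, and Mayer--Vietoris concludes.
\end{proof}

Let $\PP^\circ$ be $\PP^1$ minus three points. The free orbits of $V\subset\SO_3$ on $\PP^1$ form a copy of $\PP^\circ$ in $B_4(\PP^1)$. Every four-point set is a free orbit of a unique Klein group, so $[B_4(\PP^1)/\SO_3]=[\PP^\circ/S_4]$. The boundary map and restriction give an $\F_2[w_2,w_3]$-linear map
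\[ \psi:h^{*+7}(\Lambda_{11})=H^{BM,\SO_3}_{13-*}(\Phi_4)\to H^*_{S_4}(\PP^\circ)\to H^*(BV)\otimes H^*(\PP^\circ). \]

\begin{lemma}\label{lem:phi}
The source of $\psi$ is free over $\F_2[w_2,w_3]$ on classes $z_0,z_1,z_2,z_3$ of degrees $0,1,2,3$. The kernel of $\psi$ has rank at most one. Moreover $2h(\Lambda_{11};\Z_{(2)})=0$.
\end{lemma}

\begin{proof}
Up to a shift we may replace $\Phi_4$ by the cone of measures supported on $\le4$ points. The link of its $V$-fixed locus is the sphere $\PP^1/V$ with three arcs attached. The arcs join in pairs the three orbits of size $2$. The reduced homology of this link has dimension $4=b(\Phi_4)$. So Lemma \ref{lem:rank} and \eqref{eq:braid} give the first and last claims.

After localization, and up to an invertible Euler class, $\psi$ is the restriction of this reduced homology to the open subset $\PP^\circ$ of the link. The complement is a circle, so the kernel has dimension at most one.
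\end{proof}

\begin{propos}\label{prop:K}
The boundary maps give an exact sequence
\[ 0\to h^n(\cK)\to h^n(\Lambda_{11})\to h^{n+1}(\Lambda_9\cup\Lambda_{10})\to h^{n+2}(\Lambda_8)\to0. \]
Consequently $h(\Zz)$ is free over $\F_2[c_2,c_3]$, with generators counted by $t^6[2]P_2$, and $2h(\Zz;\Z_{(2)})=0$.
\end{propos}

\begin{proof}
Consider the pairs formed by a conic and a measure on it that is not in $\Lambda_{\le7}$. This space maps properly to $\cK\sm\Lambda_{\le7}$. The map is a $\PP^1$-bundle over $\Lambda_8$ and bijective elsewhere. By Lemma \ref{lem:cone}(1), applied to the node, the pairs with singular conic form an acyclic subspace.

By naturality of boundary maps, the last arrow of the sequence is therefore the transfer $H^*(BD_8)\to H^*(BS_4)$, which is onto. The previous arrow is the boundary map to $H^*_{S_4}(\PP^\circ)$, followed by the residue at the three singular members of the pencil. By Lemma \ref{lem:lp}, it remains to show that its image is the whole kernel of the transfer. That kernel has Poincar\'e series $(t+t^2)/(1-t^2)(1-t^3)$.

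Write the pencil as $a_1x^2+a_2y^2+a_3z^2$ with $\sum a_i=0$. An $S_3$-invariant class $\gamma\in H^*(BV)\otimes H^*(\PP^\circ)$ is determined by its value $\gamma(0)\in D$ at a point and its residue $\rho(\gamma)$ at $a_3=0$. The three residues are conjugate and add up to zero. Hence
\[ \rho(\gamma)\in D\chi_3\oplus D\chi_3^2,\qquad\rho(\gamma\gamma')=\rho(\gamma)\gamma'(0)+\gamma(0)\rho(\gamma'). \]
The module $D\chi_3\oplus D\chi_3^2$ has the Poincar\'e series above. So it suffices to show that $\rho\psi$ maps onto it.

The conic bundle has total Stiefel--Whitney class $\prod_i(1+\chi_i+(a_j/a_k))$, where $(\cdot)$ is the Kummer class and $\{i,j,k\}=\{1,2,3\}$. Thus
\[ w_i(0)=d_i,\qquad\rho(w_2)=\chi_3,\qquad\rho(w_3)=\chi_3^2,\qquad\rho(w_2w_3)=d_3\chi_3+d_2\chi_3^2. \]
For degree reasons $\psi(z_1)=0$. By Lemma \ref{lem:phi}, $z_1$ then generates the kernel of $\psi$. In particular $\psi(z_0)=1$.

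For $i=2,3$, add $w_iz_0$ to $z_i$ if necessary, so that $\rho\psi(z_i)=0$. As $\psi(z_i)\ne0$, we get $\psi(z_i)(0)=d_i$. The image of $\rho\psi$ is thus an $\F_2[d_2^2,d_3^2]$-module containing the products of $1,d_2,d_3$ with the three residues displayed. These products generate $D\chi_3\oplus D\chi_3^2$, so the sequence is exact.

Its last three terms are free over $\F_2[c_2,c_3]$. Their Bockstein complexes are exact, by Lemma \ref{lem:phi} and \eqref{eq:D8}. The same then holds for $h(\cK)$, whose generators are counted by $t^7([4]-t^2-t^3)P_2$. Finally $h^n(\Zz)=h^{n+1}(\cK)$, because $\cC$ is acyclic.
\end{proof}

\section{Quartics at the prime two}\label{s5}

Set $R:=\Z_{(2)}[c_2,c_3]$, so that $A_{(2)}=R/(8c_2,4c_3)$. Let $X:=[U/\SL_3]$. This is a $\Gm$-torsor over $\cQ$, and the discriminant has odd degree on its fibres. So the class $\varepsilon\in H^1(X)$ of the discriminant gives, over $\Z_{(2)}$ and over $\F_2$,
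\begin{equation}\label{eq:X}
H^*(X)=H^*(\cQ)\oplus\varepsilon H^*(\cQ).
\end{equation}

\subsection{Ciani quartics}
The $V$-invariant quartics are the forms $q(x^2,y^2,z^2)$, with $q$ a symmetric matrix. Such a quartic is smooth exactly when the seven principal minors of $q$ are nonzero. Let $\cY:=[U^V/T]$.

Normalize $q_{ii}=1$, and put $r_k:=q_{ij}$, $m_k:=1-r_k^2$ and $m_0:=\det q$. Then $\cY$ is the complement of $m_0m_1m_2m_3=0$ in $[\C^3/\mu_4^2]$, where $(s_1,s_2,s_3)$ multiplies $r_k$ by $s_k^2$.

Let $\cD_k$ be the locus where only $m_k$ vanishes. Its quartics have four nodes if $k=0$, and two otherwise. Normalizing the kernel of $q$ to be spanned by $(1,1,1)$ gives $\cD_0\simeq BV\times B_2(\PP^\circ)$.

\begin{lemma}\label{lem:ciani}
Over $\F_2$, the residue $H^*(\cY)\to H^{*-1}(\cD_0)$ is onto, with kernel $H^*(\cY\cup\cD_0)$. Iterated residues along $m_1,m_2,m_3$ filter this kernel, with graded pieces
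\[ H^*(B\mu_4^2),\quad H^{*-1}(B(\mu_4\times\mu_2))^{3},\quad H^{*-2}(BV)^3,\quad H^{*-3}(BV)^2. \]
The module $H^*(\cQ;\F_2)$ has rank $64$ over $R/2$.
\end{lemma}

\begin{proof}
The groups listed are the terms of the Leray spectral sequence for the normal crossings divisor $m_1m_2m_3=0$. Take a component $\{r_k=\pm1,\ k\in I\}$ of an intersection, with stabilizer $\Gamma$. Let $r_k$ run over a small circle around $\pm1$ for $k\in I$, and set $r_k=0$ otherwise. This defines a map $B\Gamma\times(S^1)^I\to\cY\cup\cD_0$.

These maps realize all the terms of the dual spectral sequence, which therefore degenerates. They also avoid $\cD_0$, because $m_0=1+2r_1r_2r_3-\sum r_k^2$. At $(1,1,1)$ one takes two radii much smaller than the third, and uses $m_0(r,1,1)=-(1-r)^2$. So $H^*(\cY\cup\cD_0)$ injects into $H^*(\cY)$, and the Gysin sequence is short exact.

By \eqref{eq:BCT}, $\cY$ has Poincar\'e series $(1+4t+6t^2+5t^3)/(1-t)^2$. Its rank over $\F_2[\ell_1,\ell_2]$ is thus $64$. By localization this is the rank of $H^*_T(U)=\F_2[\ell_1,\ell_2]\otimes_{R/2}H^*(\cQ)$.
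\end{proof}

\subsection{Vanishing of the boundary maps modulo two}
\begin{propos}\label{prop:deg}
For $G=\SL_3$, all mod $2$ boundary maps between consecutive unions of the pieces below vanish. The module $H^*(\cQ;\F_2)$ is free over $R/2$, with generators counted by
\begin{align*}
N(t):={}&1+t^2+3t^3+2t^4+3t^5+2t^6+2t^7+2t^8\\
&+(t^4+2t^5+4t^6+3t^7+t^8+t^9)P_2.
\end{align*}
\end{propos}

\begin{proof}
Attach a polynomial to each piece, as follows.
\[\begin{array}{c|c|c|c|c|c}
Z_0&Z_1&Z_2&Z_3\cup Z_4&Z_5&Z_6\cup Z_7\\
1&tP_1&t^2[3]P_1&t^3[2]P_1&t^3[7]&t^4[2]P_1\\ \hline
Z_8&Z_9&Z_{10}&Z_{11}&\Zz&\Zt\\
t^4[4]P_2&t^5[2][3]P_2&0&t^5[4]P_2&t^6[2]P_2&t^6[2][4]P_2
\end{array}\]
In the first row the polynomial counts the ordinary homology, by Lemma \ref{lem:lines} and the computation of $\Fl/S_k$. In the second row the equivariant homology is free over $R/2$ by Section \ref{s4}, and the polynomial counts its generators. For the last entry, $h(\Zt)=H^{*-6}(BS_4\times\C^*)$.

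The polynomials add up to $(1+t)N(t)$, whose value at $1$ is $128$. By Lemma \ref{lem:ciani} and \eqref{eq:X}, this is the rank of $h(\cZ)$. So equality holds in Lemma \ref{lem:rank} throughout the first row, and every boundary map has rank zero. By induction on the number of pieces, the targets of these maps are free, so the maps vanish. Finally, $H^*(\cQ;\F_2)$ is a graded summand of a free module.
\end{proof}

\subsection{Integral coefficients}
Write $H:=H^*(\cQ;\Z_{(2)})$. The Fermat quartic is fixed by $\mu_4^2$ and by the quaternion group $Q_8\subset\SL_2\subset\SL_3$. In positive degrees, the kernel of $R\to H^*(B\mu_4^2)$ consists of the multiples of $4$. On $Q_8$ we have $c_3=0$, and $c_2^k$ has order $8$ for $k>0$. Hence $A_{(2)}\to H$ is injective.

We define $\theta\in H^9$ as a Massey product. Let $c_3'$ be $c_3$ or $c_3+c_1c_2$. Choose lifts $v_2,v_3\in H^*(B\GL_3,\cQ)$ of $8c_2$ and $4c_3'$. Then $c_3'v_2-2c_2v_3$ is the coboundary of a unique class $\theta$. Any choices will do.

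\begin{propos}\label{prop:2H}
There is a class $\omega\in H^6$ such that
\[ 2H=\frac{R}{(4c_2,2c_3)}\cdot2\ \oplus\ \frac{R}{(2)}\cdot2\theta\ \oplus\ \frac{R}{(2c_2,c_3)}\cdot2\omega. \]
\end{propos}

\begin{proof}
Take $G=\SL_3$. By Proposition \ref{prop:deg} we can apply Lemma \ref{lem:half} at every step. By Lemmas \ref{lem:rank}, \ref{lem:lines}, \ref{lem:phi}, Proposition \ref{prop:K} and \eqref{eq:D8}, the only pieces with $2h\neq0$ are $Z_0,Z_1,Z_2,Z_5$ and $\Zt$.

By Proposition \ref{prop:kos}, the first four form the Koszul complex of the classes $\alpha_i/2$. Up to units these are $0,4c_2,2c_3$. Its homology is
\[ \big(R/(4c_2,2c_3)\oplus(R/2)\vartheta\big)\otimes\Lambda[e_1], \]
where $\vartheta$, of degree $9$, is the primitive syzygy between $4c_2$ and $2c_3$. The differential $d_2$ vanishes by parity, and the third Koszul homology is zero. So this is the associated graded module of $2h(F_3)$.

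The $2$-primary cohomology ring of $S_4$ is generated by classes of order $2$ in degrees $2,3$ and one class of order $4$ in degree $4$ \cite{Tho}. The powers of $c_2$ have order $4$ on $\Z/4\subset S_4$, and $2c_3=0$. So $2H^*(BS_4)\simeq R/(2c_2,c_3)$, and $2h(\Zt)$ is the sum of two copies of this module, generated in degrees $6$ and $7$.

The boundaries of these generators lie in $2h^7(F_3)=\Z/2$ and $2h^8(F_3)=\Z/4$. Both groups inject into $2H^*(X)$. Indeed, $2H^*(X)$ contains $2\varepsilon c_3$ and $2c_2^2$, of orders $2$ and $4$, while $2h(\Zt)$ has no torsion in these degrees. So the last boundary map vanishes.

Now use \eqref{eq:X}. Restriction to $\Zt$, for the group $\GL_3$, gives a surjection $2H\to2H^{*-6}(BS_4)$. In each positive degree its kernel has the same order as $R/(4c_2,2c_3)\oplus(R/2)\vartheta$. The kernel contains $2A_{(2)}$ and $2\theta$.

Under the identification $H^{n}(B\SL_3,X)=h^{n-1}(\cZ\sm F_0)$, the classes $e_2,e_3$ lift $\alpha_2,\alpha_3$. So $v_2,v_3$ differ from unit multiples of $e_2,e_3$ by elements of $H^3(X)$ and $H^5(X)$. We have $2H^3(X)=0$, and $2H^5(X)$ is generated by the Koszul class $c_2e_1$. Hence $2\theta$ represents a unit multiple of $\vartheta$ modulo $Re_1$. Counting orders, the kernel is $2A_{(2)}\oplus(R/2)\cdot2\theta$.

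Choose $\omega\in H^6$ restricting to $1\in H^0(BS_4)$. Then $4c_2\omega$ is a multiple of $2c_2c_3$ that is killed by $c_3$, so it is zero. Also $2c_3\omega=2ac_2^3+2bc_3^2$ for some $a,b$, and restriction to $Q_8$ gives $2ac_2^3=0$. Replace $\omega$ by $\omega-bc_3$.
\end{proof}

\begin{theorem}\label{thm:two}
There are classes $\eta_i$ with $\sum t^{\deg\eta_i}=g(t)$ such that
\[ H=A_{(2)}\oplus(R/4)\,\theta\oplus R/(4c_2,2c_3)\,\omega\oplus\bigoplus_i(R/2)\,\eta_i. \]
\end{theorem}

\begin{proof}
Consider the exact sequence $0\to H/2\to H^*(\cQ;\F_2)\to H[2]\to0$. No nonzero element of $H/2$ is killed by both $c_2$ and $c_3$, since the middle term is free. By Proposition \ref{prop:2H}, the same holds for $2H\cap H[2]$. So it holds for $H[2]$, which thus has positive depth over $\F_2[c_2,c_3]$. Therefore $H/2$ has depth two, and is free.

By Proposition \ref{prop:2H}, the classes $1,\theta,\omega$ are part of a basis of $H/2$, and they generate $H$ modulo $H[2]$. So we may complete the basis by classes $\eta_i\in H[2]$. The resulting map from the direct sum to $H$ is bijective modulo $2$, and bijective on the multiples of $2$. It is then bijective.

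The universal coefficient theorem gives
\[ N(t)=(1+t^6)(1+t^3+t^5-t^9)+(1+t^{-1})\Big(t^9+\sum t^{\deg\eta_i}\Big), \]
and solving yields $g(t)$.
\end{proof}

\subsection{Products modulo two}
For $0\le k\le3$, let $\eu_k\in H^*(\cD_k;\F_2)$ be the Euler class of the reduced permutation bundle of the nodes. Let $f_0$ be the Ciani quartic with $r=(-1,-1,-1)$, and $f_1$ the one with $r=(-1,-1,0)$. They have six and four nodes.

Both are fixed by the group $D_8$ generated by $V$ and $(x,y,z)\mapsto(y,x,-z)$. Let $V'$ be its other Klein subgroup. Since $V'$ is conjugate to $V$, an $S_3$-invariant class on $\cY$ can be restricted to $B\Gamma\times T_{f_i}^\Gamma$ for both $\Gamma=V$ and $\Gamma=V'$. Write $H^*(B\mu_4^2;\F_2)=\Lambda[u_1,u_2]\otimes\F_2[\ell_1,\ell_2]$.

\begin{theorem}\label{thm:ring}
Restriction identifies the ring $H^*(\cQ;\F_2)$ with the set of $S_3$-invariant classes $\gamma\in H^*(\cY;\F_2)$ such that:
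\begin{enumerate}
\item the residue of $\gamma$ along $\cD_k$ is divisible by $\eu_k$, for $0\le k\le3$;
\item for $f=f_0$ and $f=f_1$, the two quotients $\eu_f^{-1}\int_{T_f^\Gamma}\gamma$, with $\Gamma=V,V'$, are polynomials that agree on $V\cap V'$;
\item at the Fermat quartic, the coefficient of $u_1u_2$ in $\gamma$ is divisible by $c_3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Restriction is injective, by freeness and localization. Let $\gamma$ come from $\cQ$. Formula \eqref{eq:loc} gives (2). Applied to the torus bundles over $\cD_k$, it gives (1). No information is lost by localizing there: $V$ acts trivially on the quartics in $\cD_k$, so $H^*(\cD_k)$ is torsion-free over $\F_2[\ell_1,\ell_2]$.

For (3), it suffices that the torus $\{a_1x^4+a_2y^4+z^4:|a_i|=1\}$ bound mod $2$ among the smooth quartics $\phi(x,y)+z^4$. These are all fixed by $\mathrm{diag}(-1,-1,1)$, so the coefficient is then divisible by $\ell_3$, and by symmetry by $c_3$. These quartics form a $\C^*$-bundle over $B_4(\PP^1)$, and the torus is the circle bundle over a loop. Multiplication by the Euler class on $H^1(B_4(\PP^1))=\F_2$ is restriction to $B_3(\C)$ followed by the Gysin map. It is injective by Lemma \ref{lem:cone}(2). So integration over the fibre kills every class of degree $2$, and the torus bounds.

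Conversely, filter the classes satisfying (1)--(3) as in Lemma \ref{lem:ciani}. We bound the Poincar\'e series of each graded piece, multiplied by $(1-t^4)(1-t^6)$.

\emph{Residue along $\cD_0$.} An element of order $3$ in $S_3$ acts nontrivially on $H^1(B_2(\PP^\circ))$ and has one fixed point on $B_2(\PP^\circ)$. By the Lefschetz formula, $H^1$ and $H^2$ are both the permutation module. As $\eu_0=d_3$, the bound is $t^4(1+t[3]+t^2[3])P_2$.

Assume from now on that this residue vanishes. The group $V'$ has a free orbit of nodes on $f_0$ and on $f_1$. So its integrals in (2) vanish, and the quotients for $V$ are divisible by $\chi_3$.

\emph{Triple residues.} They lie in $D$. The one at $(1,1,1)$ is divisible by $d_3$, by (1). The one at $f_0$ is divisible by $d_3^2$, by (2). The bound is $(t^6+t^9)P_2$.

\emph{Double residues.} The one at $f_1$ determines the others. It is $S_2$-invariant and divisible by $d_3$. The bound is $t^5[3]P_2$.

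\emph{Simple residues.} Write $H^*(B(\mu_4\times\mu_2))=\Lambda[u]\otimes\F_2[\ell_1,\eu_3]$. Its quotient by $\eu_3$ is $H^*(B\mu_4)$. This injects into the cohomology of the double cover of $\cD_3$ defined by $\eu_3$, as one sees on a small circle $r_1=-r_2$, on which $\mu_4$ acts through a sign. So by (1) the residue is $\eu_3$ times an element of the $S_2$-invariant ring $\Lambda[u]\otimes\F_2[\ell_1\ell_2,\eu_3]$. The bound is $t^2[2][6]$.

\emph{The Fermat point.} By (3), the bound is $1+t^3+t^5+t^8$.

The five bounds add up to $N(t)$. By Proposition \ref{prop:deg}, every such class comes from $\cQ$.
\end{proof}

\section{Quartics at odd primes}\label{s6}

In this section $G=\GL_3$ and $2$ is inverted.

\begin{lemma}\label{lem:odd}
We have $h(Z_9)=h(Z_{10})=0$ and $h(\Zt)=H^{*-6}(BS_4)$. The modules $h(Z_8)$, $h(Z_{11})$, $h(\Zz)$ are killed by $3$ and by $c_1$. They vanish below degrees $6,7,8$ respectively, and $h^6(Z_8)=\Z/3$.
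\end{lemma}

\begin{proof}
On $\Gm\times\SO_3$ the class $c_1$ is divisible by $3$. With \eqref{eq:braid}, this settles everything except $\Zz$.

For $\Zz$, restrict to the stabilizer of a point $x\in\PP^2$. This is injective on $h$, by the projective bundle formula. The measures supported on a conic through $x$ form an acyclic cone. Its complement in $\cK$ is the part of $\Lambda_9\cup\Lambda_{10}\cup\Lambda_{11}$ lying over the conics that miss $x$.

The fibres of $\Lambda_{10}$ are acyclic. So are those of $\Lambda_9$, whose supports form $B_2(\C)^2$. The smooth conics missing $x$ form one orbit, with stabilizer $\Gm\times\mathrm O_2$, and the fibre $\Phi_4$ contributes a single $\Z/3$. So $h(\cK)$ is killed by $3$ and $c_1$, and vanishes below degree $9$.
\end{proof}

For $p\ge5$ the $\alpha_i$ form a regular sequence over $\Z_{(p)}$, with quotient $A_{(p)}=\Z_{(p)}[c_3]/(7c_3)$. Proposition \ref{prop:kos} and Lemmas \ref{lem:lines} and \ref{lem:odd} give
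\begin{equation}\label{eq:large}
H^*(\cQ;\Z_{(p)})=A_{(p)}\oplus\Z_{(p)}\omega.
\end{equation}
Adding a multiple of $c_3$ to $\omega$, we get $c_3\omega=0$, and therefore $\omega^2=0$. For the rest of the section, coefficients are in $\Z_{(3)}$.

\subsection{Automorphisms of order three}
There are two conjugacy classes of subgroups of order $3$ in $\PGL_3$, and the stack $\cQ'$ of Lemma \ref{lem:brown} has two components.

The first consists of the curves $z^3=x^4+a_2x^2+a_3x+a_4$, modulo $\Gm$ acting on the $a_i$ with weights $6,9,12$. The space $B_4(\C)$ is $3$-locally a homology circle, detected by the discriminant, which has weight $36$. So this component has cohomology $\Z_{(3)}[\nu]/(9\nu)$. The Hodge bundle has weights $1,2,5$.

The second is $\Sigma\times BS_3$, where $\Sigma\subset\C^2$ parametrizes the smooth quartics
\[ x^2y^2+z(x^3+y^3)+bxyz^2+az^4. \]
Let $C_3\subset S_3$ be the subgroup of order $3$. The complement of $\Sigma$ is the union of the line $a=0$ and a curve $\Delta$, parametrized bijectively by $(a,b)=(s^3+s^4,-3s-2s^2)$. The general quartic on the line has one node, and the general quartic on $\Delta$ has three non-collinear nodes.

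The curve $\Delta\sm\{a=0\}$ is homeomorphic to $\C\sm\{0,-1\}$. So $H^1(\Sigma)$ is free on the classes of the two equations. Likewise $H_2(\Sigma)$ is free on the tubes $T_0,T_\infty$ over loops around $s=0$ and $s=\infty$. The product of the two classes takes the values $\pm3$ on $T_0$ and $\pm4$ on $T_\infty$, these being the orders of $a$.

With $q=\lambda_1^2+\lambda_2$ we have $A_{(3)}=\Z_{(3)}[\lambda_1,q]/(9\lambda_1,3q,\lambda_1q)$. On the first component, $\lambda_1=8\nu$ and $q=81\nu^2=0$. On the second, $\lambda_1=0$ and $q$ is the periodicity class in $H^4(BS_3)$.

So in positive degrees $A_{(3)}$ maps isomorphically onto the cohomology of the disjoint union of the first component and $\{\mathrm{pt}\}\times BS_3$. Hence $H^*(\cQ)=A_{(3)}\oplus I$, where the ideal $I$ is the kernel of this restriction.

\subsection{Low degrees}
\begin{theorem}\label{thm:three}
The map $I^n\to(H^{>0}(\Sigma)\otimes H^{>0}(BS_3))^n$ is bijective for $n\ne6$ and onto for $n=6$. We have $I^6\simeq\Z_{(3)}\oplus\Z/3$, and the torsion of $I^6$ vanishes on $T_0$.
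\end{theorem}

\begin{proof}
Lemma \ref{lem:brown} gives the case $n>6$, and the surjectivity for $n=6$.

The class $\alpha_3$ eliminates $c_3$. So $H_0(\Kos)=\Z_{(3)}[c_1,q]/(9c_1,3q)$, and $H_1(\Kos)\simeq\F_3[c_1,c_2]$ is generated in degree $5$ by $\kappa:=(c_1^2-8c_2)e_1+3c_1e_2$. The higher homology is zero.

The module $h(Z_5)=H^{*-3}(B(T\rtimes S_3);\sgn)$ lives in odd degrees. Its torsion comes from the $S_3$-invariant monomials in the $\ell_i$, and starts with a $\Z/3$ in degree $5$. By Lemma \ref{lem:lines}, $h(F_3\sm F_2)$ then lives in odd degrees, and its torsion starts with a group of order $9$ in degree $5$. Moreover $h(\cZ\sm F_3)$ vanishes below degree $6$.

It follows that $I^n=0$ for $n\le4$, that $H^5(\cQ)=h^5(F_3)$, and that $h^6(F_3)$ is the degree $6$ part of $A_{(3)}$. That part has order $9$, while $H_0(\Kos)$ has order $27$ in degree $6$. So the differential from the torsion group of order $9$ has image $\Z/3$, and $H^5(\cQ)$ has order $9$.

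\emph{Degree five.} We show that a nonzero $\gamma\in H^5(\cQ)$ is nonzero on $\Sigma\times BS_3$. Suppose its image in $h(F_3\sm F_2)$ is nonzero. Then $\int_{T_f}\gamma\neq0$ in $H^2(BC_3)$, where $f$ is either a general point of $\Delta$ or the product of $z$ and a general invariant cubic. By \eqref{eq:loc}, $\gamma$ is nonzero on $BC_3\times T_f^{C_3}$. Otherwise $\gamma=\pm\kappa$, whose residue along $a=0$ is $\pm8c_2\ne0$.

\emph{Degree six.} The generator of $h(F_4\sm F_3)\simeq\F_3[c_1,c_2]$ has nonzero boundary in $h(F_3)$. If not, $h(F_4)$ would map onto $\F_3[c_1,c_2]$. But by Lemmas \ref{lem:odd} and \ref{lem:brown},
\[ h(F_4)[c_1^{-1}]=H^*(\cQ)[c_1^{-1}]=(\Z/9)[\nu^{\pm1}]. \]
This is finite in each degree, and $\F_3[c_1^{\pm1},c_2]$ is not.

So $I^6$ embeds with finite index in $h^6(\cZ\sm F_4)\simeq\Z_{(3)}\oplus\Z/3$. It also maps onto $(\Z/3)^2$, which determines it.

Finally, $(b,a/b^3)$ are local coordinates on the $C_3$-invariant deformations of $f=z(x^3+y^3+xyz-z^3/27)$. This quartic is a union of four lines, and its nodes form two free orbits. The discriminant there has the transverse branches $b=0$ and $\Delta$, so $T_0=T_f^{C_3}$. A torsion class of degree $6$ has integral zero over $T_f$. By \eqref{eq:loc} it vanishes on $T_0$.
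\end{proof}

\section{Hyperelliptic curves}\label{s7}

By \cite{AV}, $\cH_3=[U_8/(\SO_3\times\Gm)]$, where $U_8$ is the space of squarefree binary octics and $\Gm$ acts with weight $2$. Let $\tau$ generate $H^2(B\Gm)$. Let $x$ be the equivariant Chern class of the tangent bundle of $\PP^1$, and $p_1=x^2\in H^4(B\SO_3)$. With a suitable sign for $\tau$, we have $\lambda_1=3\tau$ and $\lambda_2=3\tau^2-p_1$.

Repeat Section \ref{s1} with measures on $\PP^1$. For $0\le k\le4$ we get a stratum $Y_k$ of measures with $k$ points, where $\dim L_\mu=9-2k$. The last stratum is $Y_5=\Phi_4$. The shift of $Y_k$ is $k$.

The jet bundle has Euler class $(2\tau+4x)(2\tau+3x)$, up to the sign of $\tau$. With $\gamma_1=1$ and $\gamma_2=x$, the construction of Proposition \ref{prop:kos} gives the Koszul complex of
\[ \beta_1=28\tau,\qquad\beta_2=8\tau^2+24p_1. \]

\begin{propos}\label{prop:H2}
The class $\tau$ is not a zero divisor on $H^*(\cH_3;\F_2)$, whose Poincar\'e series is $(1+t^2[6])/(1-t)(1-t^2)(1-t^3)$. Moreover
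\[ 2H^*(\cH_3;\Z_{(2)})=2\cdot\big(\Z_{(2)}[\tau,p_1]/(4\tau,8p_1)\big). \]
\end{propos}

\begin{proof}
Take first the group $\SO_3$ and coefficients $\F_2$. Up to shift, $h(Y_1)=H^*(B\Gm)$ and $h(Y_3)=H^*(BS_3)$. These have rank zero, and restrict injectively to a subgroup $\Z/2$. By Lemma \ref{lem:rank} and the fixed loci in Lemma \ref{lem:phi}, the modules for $k=0,2,4,5$ are free. Their generators are counted by
\[ 1,\qquad t^2[3],\qquad t^4(1+t+2t^2+2t^3),\qquad t^5[4]. \]
So the ranks add up to $14$, and $\sum b(Y_k)=1+2+3+4+6+4=20$.

On the other hand, $U_8^V=\C^*\times B_2(\PP^\circ)$ and $U_8^{\Z/2}=\C^*\times B_4(\C^*)$. By \eqref{eq:BCT} these have $b=14$ and $b=20$. Hence the boundary maps vanish in localized $V$-equivariant homology, and in $\Z/2$-equivariant homology.

The same holds after multiplying $V$ and $\Z/2$ by $\mu_2\subset\Gm$, which acts trivially. For $\SO_3\times\Gm$, each $h(Y_k)$ is obtained by adjoining $\tau$, and it injects into the product of these two theories. By induction on $k$ so does $h(Y_{\le k})$, and all boundary maps vanish. Adding the Poincar\'e series proves the first claim.

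Now apply Lemma \ref{lem:half}. For $k=3$ we have $2h(Y_3)=0$, since $2H^*(BS_3;\sgn\otimes\Z_{(2)})=0$. For $k=4,5$ we have $2h(Y_k)=0$ by Lemmas \ref{lem:cone}, \ref{lem:rank} and \eqref{eq:braid}.

For $k=0,1,2$ the torsion is killed by $2$, and the quotient is free over $\Z_{(2)}[\tau,p_1]$. The bases are $\{1\}$, $\{e_1,e_2\}$ and $\{\frac12e_1e_2\}$. The factor $\frac12$ arises because $e_1e_2$ pulls back to $\pm2x$ on ordered pairs, while the twisted Euler class of $\mathrm O_2$ pulls back to $x$.

The halved differentials are therefore $e_i\mapsto\beta_i/2$ and $\frac12e_1e_2\mapsto(\beta_1e_2-\beta_2e_1)/4$. As $\beta_1/4$ and $\beta_2/4$ are coprime, the only homology is $\Z_{(2)}[\tau,p_1]/(2\tau,4p_1)$.
\end{proof}

\begin{propos}\label{prop:Hodd}
We have $H^*(\cH_3;\Z[1/6])=\Z[1/6][\tau]/(7\tau)$. The ideal $H^{>0}(\cH_3;\Z_{(3)})$ is free over $\F_3[\lambda_2]$, on $\lambda_2$ and one class of degree $5$.
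\end{propos}

\begin{proof}
Invert $2$. Then $\beta_1,\beta_2$ is a regular sequence. The strata $Y_3,Y_4,Y_5$ contribute only $3$-torsion, and in degrees $\le5$ only one $\Z/3$, in degree $5$. This gives the first claim, and the second in degrees $\le4$. It also shows that $H^5$ has order at most $3$.

The stack $\cH_3'$ is the quotient of the family $y^2=x(x^6+ax^3+1)$, $a\neq\pm2$, by a group of order $24$. Its subgroup $S_3\times\Z/2$ fixes $a$, and the other elements change the sign of $a$. So $\cH_3'$ has the $3$-local cohomology of $S^1\times BS_3$. Lemma \ref{lem:brown} concludes.
\end{proof}

\section{The integral cohomology of $\cM_3\sm\cH_3$ and $\cM_3$}\label{s8}

\begin{proof}[Proof of Main Theorem \ref{mt1}]
Take $\theta$ and the $\eta_i$ from Theorem \ref{thm:two}. Let $\xi_1,\xi_2$ be a basis of $I^5$, and let $\zeta$ generate the torsion of $I^6$. Choose a generator $\omega$ of $H^6(\cQ;\Z)$ modulo torsion. Correct it by torsion classes, so that it lies in $I$ at the prime $3$ and is normalized as in Proposition \ref{prop:2H} and \eqref{eq:large} at $2$ and $7$.

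The decomposition then holds at every prime, by Theorems \ref{thm:two} and \ref{thm:three} and by \eqref{eq:large}. At the prime $3$, products in $I$ are computed on $\Sigma\times BS_3$. There only $H^1(\Sigma)\cdot H^1(\Sigma)$ contributes. Modulo $3$ it vanishes on $T_0$ but not on $T_\infty$, and the same is true of $\zeta$. So $\xi_1\xi_2=\lambda_2\zeta$ for the right sign of $\zeta$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mt2}]
We use the Gysin sequence
\[ \cdots\to H^{n-2}(\cH_3)\xrightarrow{i_*}H^n(\cM_3)\to H^n(\cQ)\xrightarrow{\partial}H^{n-1}(\cH_3)\to\cdots. \]
Since $[\cH_3]=9\lambda_1$, the composite $i^*i_*$ is multiplication by $27\tau$. The mapping class group is perfect, so $H^1(\cM_3)=0$ and $H^2(\cM_3)=\Z$. Assume $n\ge3$.

\emph{Primes $p\ge5$.} All classes have even degree, and $i^*i_*$ is bijective. So the sequence is short exact and split.

\emph{The prime $3$.} The group $H^4(\cM_3)=H^4(\cQ)$ is killed by $9$. So $i_*\lambda_2=9\lambda_1\lambda_2=0$, and $\partial$ is onto for $n=5$.

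For $n=6$, put $b=2/d^2$ and $a=(1+dc)/d^4$, and replace $z$ by $dz$. The quartics in $\Sigma$ become
\[ (xy+z^2)^2+d\,\big(z(x^3+y^3)+cz^4\big). \]
Near $s=\infty$ the curve $\Delta$ is a graph $c=c(d)$ with $c(0)=2i$. Thus $T_\infty$ is the torus $|c-2i|=\epsilon$, $|d|=\epsilon'\ll\epsilon$. For $d=e^2$ these curves are
\[ ew=xy+z^2,\qquad w^2+z(x^3+y^3)+cz^4=0 \]
in $\PP(1,1,1,2)$. They remain smooth at $e=0$, because $c^2\ne-4$.

So a double cover of $T_\infty$ bounds a family of smooth curves with $C_3$-action. Classes from $\cM_3$ therefore vanish on $T_\infty$. As $H^5(\cH_3)=\Z/3$, the map $\partial$ is onto for $n=6$, and its kernel consists exactly of the classes vanishing on $T_\infty$. The class $\zeta$ is not one of them, so this kernel is $\Z_{(3)}\oplus\Z/9$.

By $\lambda_2$-linearity, $\partial$ is onto in all positive degrees, so $H^n(\cM_3)=\ker\partial$. For $n\neq6$, this is $\Z/9\oplus\Z/3$ if $n$ is even, $\Z/3$ if $n\equiv1\pmod 4$, and zero otherwise.

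\emph{The prime $2$.} By Proposition \ref{prop:H2}, $i_*$ is injective mod $2$. As in Lemma \ref{lem:half}, $\partial$ then kills the elements of order $2$ and takes values in $2H^*(\cH_3)$. In particular $\partial\omega=0$. By the same proposition, for $\gamma\in H^{>0}(\cH_3)$,
\begin{equation}\label{eq:pure}
i_*\gamma\in4H^*(\cM_3)\ \Longrightarrow\ \gamma\in4H^{>0}(\cH_3)=\langle4p_1^k:k\ge1\rangle.
\end{equation}
Indeed, $\gamma$ is divisible by $2$ and $\tau\gamma$ is divisible by $4$.

The classes $8\lambda_2$ and $4\lambda_3$ vanish on $\cQ$, so they come from $\cH_3$. By \eqref{eq:pure}, $8\lambda_2=0$ on $\cM_3$, and $4\lambda_3$ is $0$ or $4\lambda_1\lambda_2$. The Massey product defining $\theta$ can thus be formed on $\cM_3$, and for that choice $\partial\theta=0$. By Theorem \ref{thm:two}, $\partial=0$.

It remains to see that the short exact sequence splits. A finite pure subgroup is a direct summand, so we check purity. Divisibility by $2$ is handled by the injectivity mod $2$, and divisibility by $4$ by \eqref{eq:pure}.

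Suppose $i_*\gamma=8\gamma'$ with $\gamma\ne0$. Then $n\equiv2\pmod4$ by \eqref{eq:pure}. In these degrees the torsion of $H^n(\cQ)$ is killed by $4$, so $4\gamma'=i_*\gamma''$. By \eqref{eq:pure} again, $2\gamma''=0$. Hence $i_*\gamma=0$, a contradiction. Therefore
\[ H^n(\cM_3;\Z_{(2)})\simeq H^n(\cQ;\Z_{(2)})\oplus H^{n-2}(\cH_3;\Z_{(2)}). \]

The first summand is given by Theorem \ref{thm:two}. By Proposition \ref{prop:H2}, $H^{>0}(\cH_3;\Z_{(2)})$ has one $\Z/8$ for each power of $p_1$, and one $\Z/4$ for each monomial in $\tau,p_1$ divisible by $\tau$. Its other summands have order $2$. By universal coefficients they are counted by
\[ \frac{2t^3+t^4+3t^5+2t^6+3t^7+t^8+t^9+t^{10}}{(1-t^2)(1-t^3)(1-t^4)}. \]
Adding the contributions of all primes gives the stated series.
\end{proof}

\begin{thebibliography}{DLFV21}

\bibitem[AM04]{AM} A.~Adem, R.~J.~Milgram: \emph{Cohomology of finite groups.} Second edition, Springer, 2004.

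\bibitem[AV04]{AV} A.~Arsie, A.~Vistoli: Stacks of cyclic covers of projective spaces; Compos. Math. \textbf{140} (2004).

\bibitem[BC91]{BC} D.~J.~Benson, F.~R.~Cohen: Mapping class groups of low genus and their cohomology; Mem. Amer. Math. Soc. \textbf{90} (1991), no.~443.

\bibitem[BO78]{BO} P.~Berthelot, A.~Ogus: \emph{Notes on crystalline cohomology.} Princeton University Press, 1978.

\bibitem[Bis26]{Bis} E.~Bishop: The integral Chow rings of $\mathcal A_3$ and $\mathcal M_3$. Preprint: arXiv:2611.06014.

\bibitem[BCT89]{BCT} C.-F.~B\"odigheimer, F.~Cohen, L.~Taylor: On the homology of configuration spaces; Topology \textbf{28} (1989).

\bibitem[Bro82]{Bro} K.~S.~Brown: \emph{Cohomology of groups.} Springer, 1982.

\bibitem[DLFV21]{DLFV} A.~Di Lorenzo, D.~Fulghesu, A.~Vistoli: The integral Chow ring of the stack of smooth non-hyperelliptic curves of genus three; Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:2004.00052.

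\bibitem[DLP24]{DLP} A.~Di Lorenzo, R.~Pirisi: The Brauer groups of moduli of genus three curves, abelian threefolds and plane curves. Preprint (2024).

\bibitem[Loo93]{Loo} E.~Looijenga: Cohomology of $\mathcal M_3$ and $\mathcal M_3^1$; Contemp. Math. \textbf{150} (1993).

\bibitem[Per23]{Per} M.~Pernice: The (almost) integral Chow ring of $\overline{\mathcal M}_3$. Preprint: arXiv:2303.13614.

\bibitem[Qui71]{Qui} D.~Quillen: The spectrum of an equivariant cohomology ring I; Ann. of Math. \textbf{94} (1971).

\bibitem[Tho74]{Tho} C.~B.~Thomas: The integral cohomology ring of $S_4$; Mathematika \textbf{21} (1974).

\bibitem[Vas99]{Vas} V.~A.~Vassiliev: How to calculate homology groups of spaces of nonsingular algebraic projective hypersurfaces; Proc. Steklov Inst. Math. \textbf{225} (1999).

\bibitem[Xia92]{Xia1} Y.~Xia: The $p$-torsion of the Farrell--Tate cohomology of the mapping class group $\Gamma_{(p-1)/2}$; in Topology '90, de Gruyter, 1992.

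\bibitem[Xia95]{Xia2} Y.~Xia: On the cohomology of $\Gamma_p$; Trans. Amer. Math. Soc. \textbf{347} (1995).

\end{thebibliography}
\end{document}
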